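\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb,latexsym}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\kappa}{\varkappa}

\begin{document}

\title{Positive definite kernels and Viterbo's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
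We prove Viterbo's conjecture for centrally symmetric convex bodies, in all dimensions and with the sharp constant, after replacing the Ekeland--Hofer--Zehnder capacity by its semidefinite relaxation. The proof embeds a symplectic ball, and the resulting volume inequality is an equality both for the Euclidean ball and for the extremal bodies of Mahler's problem. We deduce a sharp bound on the Gromov width of Voronoi cells of lattices and find the best constant in Viterbo's inequality for the affine cylindrical capacity.
\end{abstract}

\maketitle

\section{Introduction}

The symmetric case of Viterbo's conjecture \cite{vit2000} predicts that
\begin{equation}
\label{equation:viterbo}
\vol X\ge \frac{c_{EHZ}(X)^n}{n!}
\end{equation}
for every convex body $X=-X\subset\R^{2n}$, where $c_{EHZ}$ is the Ekeland--Hofer--Zehnder capacity. Without symmetry this is false \cite{hko}. The natural way to prove such an inequality is to bound from below the Gromov width $c_G(X)$, the supremum of $\pi r^2$ over the balls of radius $r$ that embed symplectically into $X$, since $\vol X\ge c_G(X)^n/n!$.

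For the Lagrangian product $K\times K^\circ$ of a symmetric body and its polar, \eqref{equation:viterbo} is Mahler's conjecture \cite{ako}. Berezovik and Karasev \cite{bk} showed that Mahler's conjecture is also equivalent to the bound $\vol X\ge 2^n/n!$ for the bodies equal to their symplectic polar
\[
X^\omega=\{v\in\R^{2n}\mid \forall x\in X\ \ \omega(x,v)\le 1\}.
\]
Both statements now follow from the theorem $c_G(K\times K^\circ)=4$ of OpenAI \cite{openai}, which settles the conjecture for all symmetric Lagrangian products \cite{tz}. The conjecture is also known for bodies $C^2$-close to the ball \cite{abe}. A difficulty of the general case is that a proof has to be exact both on the ball and on the product of a cube and a crosspolytope.

We prove an inequality with this property for all symmetric bodies. It involves the following linear symplectic invariant.

\begin{definition}
Let $X\subset \R^{2n}$ be a centrally symmetric convex body. Call $\kappa>0$ \emph{feasible} for $X$ if there exist a compact set $S$ with $X^\omega=\conv(S\cup -S)$ and a map $u$ from $S$ to a real Hilbert space such that
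\begin{equation}
\label{equation:certificate}
|\omega(v,w)|+\langle u(v),u(w)\rangle\le\kappa\quad\text{for all}\quad v,w\in S.
\end{equation}
The \emph{semidefinite capacity} $c_{SD}(X)$ is the supremum of $2/\kappa$ over all feasible $\kappa$.
\end{definition}

To explain the definition, let $X^\omega$ be a polytope with vertices $\pm v_1,\dots,\pm v_N$. Haim-Kislev's formula \cite{hk} reads
\begin{equation}
\label{equation:hk}
c_{EHZ}(X)^{-1}=\max\sum_{i<j}\beta_i\beta_j\,\omega(v_{\sigma(i)},v_{\sigma(j)}),
\end{equation}
with the maximum over all permutations $\sigma$ and all real $\beta_i$ with $\sum|\beta_i|=1$. By \eqref{equation:certificate} this sum is at most $\frac12\kappa-\frac12\left|\sum|\beta_i|u(v_{\sigma(i)})\right|^2\le\frac12\kappa$. Thus $c_{SD}$ is a lower bound on $c_{EHZ}$ obtained by completing squares, in the way Lov\'asz's theta function \cite{lovasz} bounds the clique number of a graph. For a polytope it is the value of a finite semidefinite program. Our main result is that every bound obtained in this way is realized by symplectic balls.

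\begin{theorem}
\label{theorem:main}
Every centrally symmetric convex body $X\subset\R^{2n}$ satisfies
\[
c_G(X)\ge c_{SD}(X),\quad\text{and hence}\quad \vol X\ge\frac{c_{SD}(X)^n}{n!}.
\]
Both inequalities are equalities for Euclidean balls, for all planar bodies, for $K\times K^\circ$ with $K$ a Hanner polytope, and for symplectic $\ell_2$-sums of such bodies with a common value of $c_{SD}$.
\end{theorem}

The theorem of \cite{openai} corresponds to a map $u$ with two opposite values, and the bound for self-polar bodies corresponds to $u=0$. Our proof does not use \cite{openai}. The next simplest choice, $u(v)=v\otimes v$, gives a symplectic version of Thue's hexagon bound for lattice packings, valid in every dimension.

\begin{theorem}
\label{theorem:voronoi}
Let $X$ be the Voronoi cell of a lattice $\Lambda\subset\R^{2n}=\C^n$ whose shortest nonzero vector has length $\lambda$. Then
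\[
c_G(X)\ge\frac{\sqrt3}{2}\lambda^2.
\]
If $e^{i\pi/3}\Lambda=\Lambda$ then all normalized symplectic capacities of $X$ equal $\frac{\sqrt3}{2}\lambda^2$. If $i\Lambda=\Lambda$ then they all equal $\lambda^2$.
\end{theorem}

For comparison, the inscribed round ball has capacity $\frac\pi4\lambda^2$.

Let $c_{ZA}(X)$ be the infimum of the areas of the linear symplectic projections of $X$ to a plane. It dominates all normalized capacities. By \cite[Section~6]{bk}, an inequality $\vol X\ge b^nc_{ZA}(X)^n/n!$ for all symmetric bodies in all dimensions requires $b\le 2/3$. We show that the best constant is $b=1/2$.

\begin{theorem}
\label{theorem:affine}
Every centrally symmetric convex body $X\subset\R^{2n}$ satisfies
\[
c_{ZA}(X)\le 2c_{SD}(X)\le 2c_G(X)\le 2\,(n!\vol X)^{1/n},
\]
and the ratio of the first term to the last one can be arbitrarily close to $1$.
\end{theorem}

\begin{remark}
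We do not prove \eqref{equation:viterbo} in general. Theorem~\ref{theorem:main} proves it when $c_{SD}(X)=c_{EHZ}(X)$, and Remark~\ref{remark:pentagon} gives a body for which these numbers differ.
\end{remark}

Here is the plan of the paper.

\begin{itemize}
\item
In Section~\ref{section:reduction} we embed balls into the linear reductions of convex Hamiltonians with periodic flow.
\item
In Section~\ref{section:lorentz} we construct such a Hamiltonian from any finite sequence of unit vectors.
\item
In Section~\ref{section:proof} we combine these two results and prove Theorem~\ref{theorem:main}.
\item
In Section~\ref{section:examples} we apply it to Voronoi cells and to self-polar polytopes.
\item
In Section~\ref{section:affine} we prove Theorem~\ref{theorem:affine}.
\item
In Appendix~\ref{section:appendix} we prove two elementary smoothing lemmas.
\end{itemize}

\section{Symplectic reduction of isochronous Hamiltonians}
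\label{section:reduction}

We write $J$ for the standard complex structure, so that $\omega(x,y)=\langle Jx,y\rangle$. The Hamiltonian field of $f$ is $X_f=J\nabla f$. Thus $df(Y)=\omega(Y,X_f)$, and $\{f,g\}=\omega(X_f,X_g)$. The \emph{reduction} of a set $U\subset\R^{2N}$ by a coisotropic linear subspace $C$ is the image of $U\cap C$ in the symplectic space $C/C^{\perp_\omega}$.

\begin{definition}
A smooth even function $G$ on $\R^{2N}$ with positive definite Hessian is \emph{isochronous} if $G(z)=|z|^2/2$ near the origin and its Hamiltonian flow $\phi_t$ satisfies $\phi_\pi=-\id$.
\end{definition}

Karasev \cite{karasev} proposed to approach Mahler's conjecture through reductions of convex symplectic balls. The related question on the volume of their linear projections was raised in \cite{am}, and answered near the round ball in \cite{ab}. We need the following global statement.

\begin{theorem}
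\label{theorem:reduction}
If $G$ is isochronous then every reduction of $\{G<E\}$ of positive dimension has Gromov width at least $2\pi E$.
\end{theorem}

\begin{proof}
Write $C=\ker L$, where $L$ is a real $m\times 2N$ matrix of rank $m$ with $LJL^T=0$. We find a ball in a submanifold invariant under $\phi_t$, and then move this submanifold into $C$ without increasing $G$.

Call a map $\Phi:\R^{2N}\to\R^{2m}$ \emph{regular} if the matrix of Poisson brackets of its components is invertible everywhere. Its zero set is then a symplectic submanifold. For a smooth family $\Phi_\tau$ of regular maps there is a unique vector field $Y_\tau$ such that
\begin{equation}
\label{equation:transport}
Y_\tau\in(\ker d\Phi_\tau)^{\perp_\omega},\qquad d\Phi_\tau(Y_\tau)=-\partial_\tau\Phi_\tau.
\end{equation}
Its flow carries the zero sets to each other, as long as it exists. It does so symplectically, because $\iota_{Y_\tau}\omega$ restricts to zero on $\Phi_\tau^{-1}(0)$.

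\emph{The family of submanifolds.} For $0<\epsilon\le1$ let $s=s_\epsilon(t)$ be the increasing diffeomorphism of $\R$ with $s(0)=0$ and $\tan s=\epsilon^{-1}\tan t$. Then $s(t+\pi)=s(t)+\pi$ and
\begin{equation}
\label{equation:time}
\epsilon\,\partial_\epsilon s=-\frac12\sin 2s,\qquad
\partial_ts=\frac{\epsilon^{-1}+\epsilon}2+\frac{\epsilon^{-1}-\epsilon}2\cos2s.
\end{equation}
Put $y(t)=L\phi_t(z)$, so that $y(t+\pi)=-y(t)$, and define $F_\epsilon:\R^{2N}\to\C^m$ by
\[
F_\epsilon(z)=\int_0^\pi\dot y\,e^{-is}\,dt=i\int_0^\pi y\,e^{-is}\,ds,\qquad M_\epsilon=F_\epsilon^{-1}(0).
\]
The matrix $\psi(s)=d\phi_{t(s)}(z)$ solves $\psi'=JP\psi$ with $P(s)=t'(s)\,\nabla^2G(\phi_{t(s)}z)$, and $\psi(\pi)=-I$. Moving $(z,\epsilon)$ to $(0,1)$ deforms $P$ to the identity, so Lemma~\ref{lemma:harmonic} below applies. In its notation $dF_\epsilon=2iLA$. Since $L\Gamma L^T=0$, we have
\[
dF_\epsilon\,\Gamma\,dF_\epsilon^*=4L(A\Gamma A^*-\Gamma)L^T>0.
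\]
By Lemma~\ref{lemma:taming} below, every $F_\epsilon$ is regular.

\emph{The ball in $M_1$.} Since $F_1\circ\phi_t=e^{it}F_1$, the manifold $M_1$ is invariant. Near the origin it is the complex subspace $\{Lz=LJz=0\}$, so $M_1\cap\{G<\delta\}$ is a round ball of capacity $2\pi\delta$ for small $\delta$. A standard argument (compare \cite{kt}) extends this to all levels. Let $\alpha$ be the average of the radial primitive of $\omega$ under $\phi_t$. Invariance gives $d(\alpha(X_G))=dG$, hence $\alpha(X_G)=G$. The Liouville field $Z$ of $\alpha|_{M_1}$ therefore satisfies $dG(Z)=G$. It is complete because $G$ is proper, and its flow multiplies $G$ and $\omega$ by the same factor. Thus $M_1\cap\{G<E'\}$ is symplectomorphic to the ball of capacity $2\pi E'$ for every $E'>0$.

\emph{Monotonicity.} Put $Q=\int_0^\pi\dot y\,e^{-3is}dt$. At a point of $M_\epsilon$ both $\int_0^\pi\dot y\,e^{-is}dt$ and its conjugate $\int_0^\pi\dot y\,e^{is}dt$ vanish. Hence \eqref{equation:time} gives
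\[
\epsilon\,\partial_\epsilon F_\epsilon=-\frac Q4,\qquad
dF_\epsilon(X_G)=\int_0^\pi\ddot y\,e^{-is}dt=i\int_0^\pi\dot y\,(\partial_ts)\,e^{-is}dt=i(\epsilon^{-1}-\epsilon)\frac Q4 .
\]
Use $\tau=-\log\epsilon$ as the parameter in \eqref{equation:transport}. Then $dF_\epsilon(Y_\tau)=-Q/4$, so that
\[
dF_\epsilon(-X_G)=i(\epsilon^{-1}-\epsilon)\,dF_\epsilon(Y_\tau).
\]
Lemma~\ref{lemma:taming} yields $dG(Y_\tau)=-\omega(Y_\tau,-X_G)\le0$. Consequently the trajectories starting in $M_1$ exist for all $\tau\ge0$, and $M_\epsilon\cap\{G<E'\}$ contains a symplectic ball of capacity $2\pi E'$ for every $\epsilon$.

\emph{The limit $\epsilon\to0$.} The function $\sin s$ tends to $1$ on $(0,\pi)$. On $[-\pi/2,\pi/2]$ the function
\[
\cos s=\frac{\epsilon\cos t}{\sqrt{\epsilon^2\cos^2t+\sin^2t}}
\]
is nonnegative, is $O(\epsilon)$ outside any neighborhood of $0$, and has integral $\mu_\epsilon$ of order $\epsilon\log(1/\epsilon)$. As $\dot y\cos s$ is $\pi$-periodic, it follows that
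\[
\Psi_\epsilon=\left(\tfrac12\im F_\epsilon,\ \mu_\epsilon^{-1}\re F_\epsilon\right)\longrightarrow\Psi_0=(y(0),\dot y(0))=(Lz,\ LJ\nabla G(z))
\]
in $C^1$ on compact sets. The map $\Psi_0$ is regular. Indeed, its first $m$ components commute, and their brackets with the last $m$ components form, up to sign, the Hessian of $G$ on $C^{\perp_\omega}$. The zero set $M_0$ of $\Psi_0$ consists of the points $z\in C$ that minimize $G$ on $z+C^{\perp_\omega}$. So $M_0$ projects symplectomorphically onto $C/C^{\perp_\omega}$, and $M_0\cap\{G<E\}$ projects onto the reduction of $\{G<E\}$.

Fix $E'<E$. For small $\epsilon$ the maps $(1-\tau)\Psi_\epsilon+\tau\Psi_0$, $0\le\tau\le1$, are regular on the compact set $\{G\le E\}$, and their field \eqref{equation:transport} tends to zero uniformly on this set as $\epsilon\to0$. Its flow then embeds $M_\epsilon\cap\{G<E'\}$ into $M_0\cap\{G<E\}$. It remains to let $E'\to E$.
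\end{proof}

In the two lemmas used above, $\Gamma=-iJ$ is a Hermitian matrix acting on $\C^{2N}$. Note that $\Gamma^2=I$.

\begin{lemma}
\label{lemma:harmonic}
Consider the continuous $\pi$-periodic families $P(s)$ of real positive definite matrices for which the solution of $\psi'=JP\psi$, $\psi(0)=I$, has $\psi(\pi)=-I$. Suppose that $P$ can be deformed to the constant family $I$ within this class. Then
\[
A\Gamma A^*>\Gamma,\quad\text{where}\quad A=\frac12\int_0^\pi\psi(s)e^{-is}\,ds.
\]
\end{lemma}

\begin{proof}
We start with the second variation of Clarke's dual action, as in the index theory of \cite{ekeland}. Consider the $L^2$ space of functions $\xi:\R\to\C^{2N}$ with $\xi(s+\pi)=-\xi(s)$, and write $\xi=\sum\xi_ke^{iks}$ with $k$ odd. The operator $B=-J\frac d{ds}$ multiplies $\xi_k$ by $k\Gamma$. Hence $T=P^{1/2}B^{-1}P^{1/2}$ is compact and self-adjoint. Its fixed vectors are the functions $P^{1/2}\xi$ with $\xi'=JP\xi$, and they form a space of dimension exactly $2N$.

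The largest eigenvalue of $T$ is $1$. This is true for $P=I$, and it is a closed condition along the deformation. It is also open: the $(2N+1)$-st eigenvalue stays below $1$ after a small perturbation, so the $2N$ eigenvalues equal to $1$ remain the first ones.

Let $\xi\ne0$ solve $\xi'=JP\xi$, that is $B\xi=P\xi$, and put $w_k=\xi_k^*\Gamma\xi_k$. For an integer $j\ne0$ the function $e^{2ijs}\xi$ is not a solution. So the quadratic form of $I-T$ is strictly positive at $e^{2ijs}P^{1/2}\xi$, which means that
\[
0<\sum_kkw_k-\sum_k\frac{k^2w_k}{k+2j}=\sum_k\frac{2jk}{k+2j}\,w_k .
\]
Divide by the positive number $2j(2j+1)$ and sum over $j\neq0$. The double series converges absolutely, by the Cauchy--Schwarz inequality in $j$ and because $\sum|k||w_k|<\infty$. Moreover,
\[
\sum_{j\in\mathbb Z}\frac{k}{(k+2j)(2j+1)}
\]
equals $\pi^2/4$ for $k=1$ and telescopes to $0$ for the other odd $k$, and its term with $j=0$ equals $1$. Therefore
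\[
\frac{\pi^2}4w_1>\sum_kw_k .
\]
The left-hand side is $(A\xi(0))^*\Gamma A\xi(0)$. The right-hand side is the mean of $\xi(s)^*\Gamma\xi(s)$, which is constant because $\psi$ is real and symplectic. Thus $A^*\Gamma A>\Gamma$.

The passage to the adjoint is a classical fact on indefinite forms. The matrices $\Gamma-A^*\Gamma A$ and $\Gamma-A\Gamma A^*$ are the two Schur complements in $\left(\begin{smallmatrix}\Gamma&A^*\\A&\Gamma\end{smallmatrix}\right)$, so they have the same signature.
\end{proof}

\begin{lemma}
\label{lemma:taming}
Let $D$ be a complex $m\times2N$ matrix with $D\Gamma D^*>0$, viewed as a real linear map $\R^{2N}\to\C^m$. Then $D$ is regular. If $Y\in(\ker D)^{\perp_\omega}$ and $DY'=i\mu DY$ with $\mu\ge0$ then $\omega(Y,Y')\ge0$.
\end{lemma}

\begin{proof}
For $c\in\C^m$ let $V_c$ be the Hamiltonian vector of the function $\re(c^*Dz)$. If $D^*c=a+ib$ with real $a,b$, then $V_c=Ja$, $V_{ic}=-Jb$, and
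\[
\omega(V_c,V_{ic})=\omega(b,a)=\tfrac12c^*D\Gamma D^*c>0\quad\text{for}\quad c\ne0.
\]
This proves regularity. Every $Y\in(\ker D)^{\perp_\omega}$ equals $V_c$ for some $c$, and then
\[
\omega(Y,Y')=-\re(c^*DY')=\mu\im(c^*DY)=\mu\,\omega(V_c,V_{ic})\ge0.\qedhere
\]
\end{proof}

\section{Isochronous Hamiltonians from the Lorentz cone}
\label{section:lorentz}

The construction of this section adds one symplectic plane at a time, like Berezovik's suspension of self-polar bodies \cite{berezovik}. In the suspension the room left for the remaining planes is measured by a number. Here it is measured by a vector in a Lorentz cone, and this is what brings in the kernel $\langle u(v),u(w)\rangle$.

\begin{theorem}
\label{theorem:lorentz}
Let $u_1,\dots,u_N$ be unit vectors in $\R^d$, let $0<c<2$ and $\epsilon>0$. There is an isochronous $G$ on $\R^{2N}$ such that every point $(q_1,p_1,\dots,q_N,p_N)$ of $\{2\pi G\le c\}$ satisfies
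\begin{equation}
\label{equation:triangular}
|q_i|+\sum_{j<i}\bigl(1-\langle u_i,u_j\rangle\bigr)|p_j|\le1+(2N+1)\epsilon,\qquad i=1,\dots,N.
\end{equation}
\end{theorem}

\begin{proof}
Take the function $\gamma:\R^2\to[0,\infty)$ given by Lemma~\ref{lemma:planar} for this $\epsilon$ and $M=2(1-c/2)^{-2}$. The function $t(a,z)=a\gamma(z/a)$, $a>0$, is jointly convex. It satisfies $\partial_at\le0$, since $\gamma$ is convex and $\gamma(0)=0$.

On $\R\times\R^d$ consider the form $[x,y]=x_0y_0-\langle x',y'\rangle$ and the cone $\mathcal C=\{x_0>|x'|\}$. We order vectors by the closure of $\mathcal C$. The vectors $\nu_j=(1,u_j)$ satisfy $[\nu_i,\nu_j]=1-\langle u_i,u_j\rangle$; in particular, they are null. For $z=(z_1,\dots,z_N)$ with $z_j=(q_j,p_j)$ define recursively
\[
R_0=(1,0),\qquad a_j=[R_{j-1},\nu_j],\qquad t_j=t(a_j,z_j),\qquad R_j=R_{j-1}-t_j\nu_j.
\]
Note that $a_j>0$ when $R_{j-1}\in\mathcal C$. Let $U$ be the open set where all $R_j$ lie in $\mathcal C$. On $U$ put $I_j=4a_jt_j$ and $\rho=[R_N,R_N]^{1/2}$. Since $[R_j,R_j]=[R_{j-1},R_{j-1}]-I_j/2$, we have
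\begin{equation}
\label{equation:telescope}
H:=I_1+\dots+I_N=2(1-\rho^2).
\end{equation}
The first expression for $H$ will give periodicity and the second one will give convexity.

\emph{Periodicity.} Any numbers $I_j\ge0$ with sum less than $2$ determine vectors $R_j\in\mathcal C$ and numbers $a_j>0$ through $R_j=R_{j-1}-I_j\nu_j/(4a_j)$. Here $a_j$ depends only on $I_1,\dots,I_{j-1}$. The corresponding fiber of the map $(I_1,\dots,I_N)$ is the product of the curves $\{4a_j^2\gamma(z_j/a_j)=I_j\}$, and the $j$-th curve bounds area $I_j$. In particular, $\{H\le c\}$ is compact.

For $i<j$ the function $I_i$ does not depend on $z_j$, so $\{I_i,I_j\}$ is a multiple of $\{I_i,a_j\}$. By induction on $j$ all these brackets vanish. By the Arnold--Liouville theorem the $I_j$ are action variables on the set where they are all positive. That is, they generate an action of $\R^N/\mathbb Z^N$ which is simply transitive on each fiber. The map $-\id$ preserves the $I_j$, so it acts on each fiber as a translation of order at most two. By continuity this translation is the same on all fibers. Near the origin $I_j=\pi|z_j|^2$, so the translation is $(\frac12,\dots,\frac12)$. Hence, by density, the flow of $H$ at time $\frac12$ is $-\id$ on all of $U$, and the $1$-periodic orbits on $\{H=E\}$ have action $E$.

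\emph{Convexity.} The map $(R,z)\mapsto R-t([R,\nu_j],z)\nu_j$ on $\mathcal C\times\R^2$ is concave, and is increasing in $R$. By induction $U$ is convex and every $R_j$ is a concave function of $z$. Differentiating twice along a line, we obtain
\[
\ddot R_j=\ddot R_{j-1}-\Bigl(\partial_at\cdot[\ddot R_{j-1},\nu_j]+\nabla^2t\,(\dot a_j,\dot z_j)\Bigr)\nu_j ,
\]
where $\nabla^2t$ is regarded as a quadratic form. By induction $\ddot R_{j-1}\le0$ and the coefficient in parentheses is nonnegative. It is positive for the first $j$ with $\dot z_j\ne0$, because $\dot a_j=0$ there. So $\ddot R_N\le0$ and $\ddot R_N\ne0$. The Lorentz norm is concave on $\mathcal C$, hence $\ddot\rho\le[R_N,\ddot R_N]/\rho<0$. By \eqref{equation:telescope} the bodies
\[
Z_E=E^{-1/2}\{H\le E\},\qquad 0<E\le c,
\]
form a smooth family of symmetric convex bodies with positively curved boundaries. For small $E$ they coincide with the ball $\{\pi|z|^2\le1\}$.

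\emph{The Hamiltonian.} The function $H$ itself need not be convex, so we run through this family more slowly. Lemma~\ref{lemma:rounding}, applied to the squared norms of the bodies $Z_E$, gives a smooth even function $\widetilde G$ with positive definite Hessian. It equals $\pi|z|^2$ near $0$, and $\{\widetilde G\le r\}=\sqrt r\,Z_{E(r)}$ for a smooth function $E(r)$ with $E(c)=c$. The dilated orbits of $H$ are closed characteristics of action $r$ on $\{\widetilde G=r\}$. In a smooth family of closed orbits the period is the derivative of the action with respect to the energy. So the flow of $\widetilde G$ traverses each of these curves in time $1$, and by symmetry it takes $z$ to $-z$ in time $\frac12$. Thus $G=\widetilde G/2\pi$ is isochronous, and $\{2\pi G\le c\}=\{H\le c\}$.

\emph{The inequalities.} Let $H(z)\le c$. We have
\begin{equation}
\label{equation:widths}
a_i=1-\sum_{j<i}\bigl(1-\langle u_i,u_j\rangle\bigr)t_j\le1 .
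\end{equation}
Writing $R_{i-1}=(x_0,x')$, we also have $x_0\le1$ and $a_i\ge x_0-|x'|\ge\frac12[R_{i-1},R_{i-1}]\ge\frac12(1-c/2)$. Hence $\gamma(z_i/a_i)=I_i/(4a_i^2)\le M$, and Lemma~\ref{lemma:planar} gives
\[
|q_i|\le(1+\epsilon)a_i,\qquad|p_i|\le(1+\epsilon)t_i+\epsilon .
\]
Together with \eqref{equation:widths} this implies \eqref{equation:triangular}.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}
\label{section:proof}

After scaling $X$ we may assume that $\kappa=1$ is feasible, and we have to show that $c_G(X)\ge2$. Given $\epsilon>0$, choose $v_1,\dots,v_N\in S$ such that the linear functions $\ell_i=\omega(v_i,\cdot)$ define a polytope
\[
X'=\{x\mid \forall i\ \ |\ell_i(x)|\le1\}\subseteq(1+\epsilon)X .
\]
It suffices to prove that $c_G(X')\ge2$. By \eqref{equation:certificate} we have $|u(v_i)|\le1$. Adding new, mutually orthogonal components to the vectors $u(v_i)$, we obtain unit vectors $u_i$ with
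\begin{equation}
\label{equation:brackets}
|\{\ell_j,\ell_i\}|=|\omega(v_j,v_i)|\le1-\langle u_i,u_j\rangle .
\end{equation}
On $\R^{2N}$ consider the independent linear functions
\[
L_i=q_i+\sum_{j<i}\{\ell_j,\ell_i\}\,p_j .
\]
They satisfy $\{L_j,L_i\}=\{\ell_j,\ell_i\}$. So $L_i\mapsto\ell_i$ is a surjection from their span onto $(\R^{2n})^*$ that preserves brackets. Its kernel $W_0$ commutes with all the $L_i$. Any complement $W_1$ of $W_0$ in the span is mapped symplectically onto $(\R^{2n})^*$. This gives a symplectic splitting $\R^{2N}=\R^{2n}\oplus V$, in which $W_1$ consists of the linear functions on the first summand and $W_0$ consists of commuting linear functions on $V$.

Choose a Lagrangian subspace $V_0\subset V$ on which $W_0$ vanishes, and put $C=\R^{2n}\oplus V_0$. Then $C$ is coisotropic, $C/C^{\perp_\omega}=\R^{2n}$, and $L_i(x,y)=\ell_i(x)$ for $(x,y)\in C$.

Let $c<2$ and $\delta>0$. By Theorem~\ref{theorem:lorentz} and \eqref{equation:brackets} there is an isochronous $G$ such that $|L_i|\le1+\delta$ on $\{2\pi G<c\}$ for all $i$. The reduction of this set by $C$ lies in $(1+\delta)X'$, and has Gromov width at least $c$ by Theorem~\ref{theorem:reduction}. Letting $c\to2$ and $\delta\to0$ proves the inequalities of the theorem.

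For the equality cases it is enough to exhibit a feasible $\kappa$ with $2/\kappa=(n!\vol X)^{1/n}$. Recall that the functions $\langle u(v),u(w)\rangle$ are exactly the real positive semidefinite kernels.

\emph{The unit ball.} Let $S$ be the unit sphere and let $\zeta$ be the Hermitian product of $v$ and $w$, so that $|\omega(v,w)|=|\im\zeta|$. The kernels $\re\zeta^{k}$ are positive semidefinite. The inequality
\[
|\im\zeta|+\frac4\pi\sum_{j\ge1}\frac{\re\zeta^{2j}}{4j^2-1}\le\frac2\pi
\]
is an equality for $|\zeta|=1$, by the Fourier series of $|\sin\theta|$. It holds for $|\zeta|\le1$ by the maximum principle. So $\kappa=2/\pi$ is feasible.

\emph{Planar bodies.} Let $S=\partial X^\omega$. The mixed areas of the segments $\bar v=[-v,v]$, $v\in S$, are $V(\bar v,\bar w)=2|\omega(v,w)|$ and $V(\bar v,X)=2$. Minkowski's inequality $V(f,X)^2\ge V(f,f)\vol X$ holds for all linear combinations $f$ of support functions. It says that the kernel $2/\vol X-|\omega(v,w)|$ is positive semidefinite. So $\kappa=2/\vol X$ is feasible.

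\emph{Lagrangian products.} For $X=K\times K^\circ$ take $S=(K\times0)\cup(0\times K^\circ)$, and let $u=1/\sqrt2$ on the first part and $u=-1/\sqrt2$ on the rest. Then $\kappa=1/2$ is feasible. For a Hanner polytope $n!\vol X=4^n$.

\emph{Sums.} Suppose that $\kappa$ is feasible for $X_1$ and $X_2$. For $X_1\oplus_2X_2$ let $S$ consist of the vectors $(av_1,bv_2)$ with $v_i\in S_i$, $a,b\ge0$, $a^2+b^2=1$. Choose one such representation of each vector and send it to $(au_1(v_1),bu_2(v_2))$. By the Cauchy--Schwarz inequality $\kappa$ is feasible. Finally, the quantity $n!\vol X$ is multiplicative under these sums. \qed

\section{Capacities of Voronoi cells and self-polar polytopes}
\label{section:examples}

\begin{proof}[Proof of Theorem~\ref{theorem:voronoi}]
Scale the lattice so that $\lambda=2$. Then $X^\circ$ is the convex hull of finitely many of the vectors $y_v=2v/|v|^2$, $v\in\Lambda\setminus0$, all of length at most $1$. Since $X^\omega=JX^\circ$, we may check \eqref{equation:certificate} on these vectors. Let $\zeta=\alpha+i\beta$ be the Hermitian product of $y_v$ and $y_w$. We use multiples of the positive semidefinite kernel $\re\zeta^2=\alpha^2-\beta^2$.

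If $w\ne\pm v$ then $|v\pm w|\ge2$, and
\[
|\alpha|\le\frac{2(|v|^2+|w|^2-4)}{|v|^2|w|^2}\le\frac12,
\]
the last step being equivalent to $(|v|^2-4)(|w|^2-4)\ge0$. As $\sqrt3|\beta|-\beta^2\le\frac34$, we get
\[
\sqrt3\,|\beta|+\re\zeta^2\le1 .
\]
This also holds for $w=\pm v$, when $\beta=0$ and $|\alpha|\le1$. So $\kappa=1/\sqrt3$ is feasible and $c_G(X)\ge2\sqrt3$.

Now let $i\Lambda=\Lambda$. If $w\notin\{\pm v,\pm iv\}$ then the estimate above, applied to $w$ and to $iw$, gives $|\alpha|,|\beta|\le\frac12$. Otherwise one of $\alpha,\beta$ vanishes. In all cases $|\alpha|+|\beta|\le1$, and therefore
\[
2|\beta|+\re\zeta^2\le2|\beta|+(1-|\beta|)^2-\beta^2=1 .
\]
So $\kappa=1/2$ is feasible and $c_G(X)\ge4$.

For the upper bounds project $X$ to the complex line spanned by a shortest vector. The image lies in a regular hexagon of area $2\sqrt3$ when $e^{i\pi/3}\Lambda=\Lambda$, and in a square of area $4$ when $i\Lambda=\Lambda$. This bounds the cylindrical capacity, and every normalized capacity lies between it and $c_G$.
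\end{proof}

The choice of $u$ for Lagrangian products extends from two isotropic pieces to any number of them.

\begin{corollary}
\label{corollary:classes}
Let $X^\omega=\conv(S\cup-S)\subseteq X$, where the compact set $S$ is covered by $k$ isotropic subspaces. Then $c_G(X)\ge2k/(k-1)$.
\end{corollary}

\begin{proof}
Split $S$ into $k$ isotropic classes and put $\kappa=(k-1)/k$. Send the classes to the vertices of a centered regular simplex of circumradius $\sqrt\kappa$. Within a class $\omega=0$ and the inner product is $\kappa$. Between classes $|\omega|\le1$ and the inner product is $-1/k=\kappa-1$.
\end{proof}

In \cite{bk} it is proved that $c_{EHZ}\ge2+1/n$ for self-polar bodies. Berezovik \cite{berezovik} constructed self-polar polytopes $P_n\subset\R^{2n}$ attaining this bound. The polytope $P_1$ is the hexagon with vertices $\pm(1,0),\pm(0,1),\pm(1,1)$. The vertices of $P_{n+1}$ are $(\pm(1,0),0)$, $(\pm(0,1),0)$, and $(\pm(1,1),v)$ for the vertices $v$ of $P_n$. By induction the vertices of $P_n$ split into $2n+1$ isotropic classes, so Corollary~\ref{corollary:classes} gives
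\[
c_{SD}(P_n)=c_G(P_n)=c_{EHZ}(P_n)=2+\frac1n .
\]

\begin{remark}
\label{remark:pentagon}
The relaxation is not always exact. There are vectors $v_1,\dots,v_5$ spanning $\R^4$ with $\omega(v_i,v_{i+1})=1$ and $\omega(v_i,v_{i+2})=0$, indices modulo $5$, because this skew matrix has rank $4$. Their only linear relation is $\sum v_i=0$, so all $\pm v_i$ are vertices of $X^\omega=\conv\{\pm v_i\}$. Formula \eqref{equation:hk} and the Motzkin--Straus theorem \cite{ms} for the pentagon give $c_{EHZ}(X)=4$. On the other hand, \eqref{equation:certificate} provides vectors $u_i$ with $|u_i|^2\le\kappa$ and $\langle u_i,u_{i+1}\rangle\le\kappa-1$. The least eigenvalue of the adjacency matrix of the pentagon is $-2\cos\frac\pi5$, so $\kappa-1\ge-\kappa\cos\frac\pi5$. Hence $c_{SD}(X)\le2+2\cos\frac\pi5<4$.
\end{remark}

\section{The affine cylindrical capacity}
\label{section:affine}

\begin{proof}[Proof of Theorem~\ref{theorem:affine}]
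Let $\kappa$ be the maximum of $\omega(v,w)$ over $v,w\in X^\omega$. It is feasible with $u=0$, so $c_{SD}(X)\ge2/\kappa$. As observed by Gluskin and Ostrover \cite{go}, the projection of $X$ to the plane spanned by a maximizing pair lies in a parallelogram of area $4/\kappa$. Hence $c_{ZA}(X)\le2c_{SD}(X)$, and Theorem~\ref{theorem:main} gives the rest of the chain.

For sharpness take $X=\{(q,p)\mid\|q\|_\infty+\|p\|_1\le1\}$, the $\ell_1$-sum of the cube and the crosspolytope. It has
\[
n!\vol X=4^n\Big/\binom{2n}n\le2n+1 ,
\]
so it is enough to show that $c_{ZA}(X)\ge2$. A symplectic projection $\Pi:\R^{2n}\to\R^2$ is a pair of linear functions with bracket $1$. The images $a_j,b_j$ of the basis vectors $\partial_{q_j},\partial_{p_j}$ therefore satisfy $\sum_j\det(a_j,b_j)=1$. The body $\Pi(X)$ contains $A=\sum_j[-a_j,a_j]$ and $B=\conv\{\pm b_j\}$. By monotonicity and linearity of the mixed area,
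\[
\vol\Pi(X)\ge V(A,B)=2\sum_j\max_k|\det(a_j,b_k)|\ge2 .\qedhere
\]
\end{proof}

\section{Appendix}
\label{section:appendix}

\begin{lemma}
\label{lemma:planar}
For $0<\epsilon$ and $M\ge1$ there is a smooth even function $\gamma\ge0$ on $\R^2$ with positive definite Hessian such that $\gamma(z)=\frac\pi4|z|^2$ near $0$, the set $\{\gamma\le t\}$ has area $4t$ for every $t>0$, and
\[
|q|\le1+\epsilon,\qquad|p|\le(1+\epsilon)\gamma(q,p)+\epsilon\qquad\text{whenever}\quad\gamma(q,p)\le M.
\]
\end{lemma}

\begin{proof}
Choose $t_0\in(0,1)$ with $2\sqrt{t_0}\le\epsilon$. Then choose $0<\delta<\frac12$ and $0<\eta<\delta/4$ so small that $(1+\eta)\max(M^\delta,t_0^{-\delta})\le1+\epsilon$. Take a smooth $\mu:\R\to[\delta,\frac12]$ with $|\mu'|\le\delta/4$ that equals $\delta$ on $[\log t_0,\infty)$ and $\frac12$ near $-\infty$. Define $a(t)$ by $ta'/a=\mu(\log t)$, $a(1)=1$, and put $b=t/a$. Both functions are increasing, and
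\[
t^2a''/a=\mu'-\mu(1-\mu)\le-\delta/4,\qquad t^2b''/b=-\mu'-\mu(1-\mu)\le-\delta/4 .
\]
Let $B$ be the body with support function
\[
h(x,y)=\theta\left(\sqrt{x^2+\eta^2y^2}+\sqrt{\eta^2x^2+y^2}\right),
\]
where $\theta<1$ is chosen to make the area equal to $4$. It is smooth, positively curved, and contained in $[-1-\eta,1+\eta]^2$. Direct differentiation gives $xh_x\ge0$, $yh_y\ge0$ and $x^2h_{xx}\le\theta\eta(|y|+|x|)\le\eta h$.

The bodies $B_t=\operatorname{diag}(a(t),b(t))B$ have area $4t$. For a fixed direction $\nu=(\nu_1,\nu_2)$ their support function is $g(t)=h(x,y)$ with $(x,y)=(a\nu_1,b\nu_2)$, and $g'>0$. Since $xh_x+yh_y=h$ and the Hessian of $h$ annihilates $(x,y)$,
\[
t^2g''\le-\frac\delta4h+(1-2\mu)^2x^2h_{xx}<0 .
\]
Define $\gamma=t$ on $\partial B_t$. This function is smooth away from the origin. Its Hessian at a point $z_0\in\partial B_t$ with outer normal $\nu$ is positive on the tangent line, by positive curvature. It is positive on all other vectors, since $\gamma(z)\ge g^{-1}(\langle\nu,z\rangle)$ near $z_0$, with equality at $z_0$, and $(g^{-1})''>0$.

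For $t\le t_0$ we have $a\le1$ and $b\le\sqrt{t_0}$. For $t_0\le t\le M$ we have $a\le M^\delta$ and $b\le t_0^{-\delta}t$. This gives the required inequalities.

Near the origin $\gamma$ is the squared norm of a smooth positively curved body of area $4$. Join this body to the disc of area $4$ by Minkowski combinations rescaled to area $4$, and apply Lemma~\ref{lemma:rounding} to their squared norms. This makes $\gamma$ equal to $\frac\pi4|z|^2$ near $0$. It preserves the areas, and changes $\gamma$ only in an arbitrarily small disc, where the inequalities are automatic.
\end{proof}

\begin{lemma}
\label{lemma:rounding}
Let $f_\sigma$, $\sigma\in[0,1]$, be a smooth family of even $2$-homogeneous functions on $\R^d\setminus0$ with positive definite Hessians, and let $r>0$. There is a smooth $\chi:(0,\infty)\to[0,1]$, equal to $0$ near $0$ and to $1$ on $[r,\infty)$, such that the equation $f_{\chi(g)}(z)=g$ defines a smooth even function $g(z)$ on $\R^d\setminus0$ with positive definite Hessian.
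\end{lemma}

\begin{proof}
Fix a smooth $\chi_0:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put $\chi(g)=\chi_0(\delta\log(g/r))$. The substitution $(z,g)\mapsto(\lambda z,\lambda^2g)$ does not change Hessians, and affects the equation only by a shift of the argument of $\chi_0$. So it suffices to consider the equations $f_{\chi_0(\tau+\delta\log g)}(z)=g$ for $1\le|z|\le2$ and $\tau\in\R$. Solutions exist by the intermediate value theorem and lie in a fixed compact subinterval of $(0,\infty)$. There the derivative of the left-hand side in $g$ is $O(\delta)$. Hence for small $\delta$ the solution is unique, smooth, and $C^2$-close to $f_{\chi_0(\tau)}$, uniformly in $\tau$.
\end{proof}

\end{document}
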